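\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\rS}{\overline{\mathscr{S}}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hq}{\hat q}
\newcommand{\fsl}{\mathfrak{sl}}

\title[Skein and cluster algebras coincide]{Skein and cluster algebras of unpunctured surfaces coincide for $\fsl_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
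\keywords{Cluster algebra; Skein algebra; Quantum trace}

\begin{document}

\begin{abstract}
Let $\Sigma$ be any triangulable unpunctured marked surface and let $n\ge2$. We prove that the reduced stated $SL_n$-skein algebra of $\Sigma$, the associated quantum cluster algebra and the quantum upper cluster algebra are equal, over the ring of integral Laurent polynomials in the quantum parameter. Surfaces with only one marked point are included. For $n=3$ we deduce the equality $\sS^q_{\fsl_3,\Sigma}[\partial^{-1}]=\sA^q_{\fsl_3,\Sigma}=\sU^q_{\fsl_3,\Sigma}$ conjectured by Ishibashi and Yuasa, as well as their covering conjecture. We also show that the reduced quantum trace of L\^e and Yu is injective for these surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The moduli space of decorated $SL_n$-local systems on a marked surface $\Sigma$ has two well-known quantizations. The first is a \emph{skein algebra}, spanned by webs on $\Sigma$. The second is the \emph{quantum cluster algebra} $\sA$ \cite{BZ} of the Fock--Goncharov seeds \cite{FG}, which is contained in the \emph{quantum upper cluster algebra} $\sU$. Muller \cite{Mu} proved that the three algebras agree when $n=2$ and $\Sigma$ is unpunctured with at least two marked points.

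In higher rank most clusters do not come from triangulations, and the comparison is harder. Ishibashi and Yuasa \cite{IY} studied the boundary-localized $\fsl_3$-skein algebra $\sS^q_{\fsl_3,\Sigma}[\partial^{-1}]$. For general $n$ its role is played by the reduced stated skein algebra $\rS(\Sigma)$ of L\^e--Sikora \cite{LS} and L\^e--Yu \cite{LY}, which maps to a quantum torus by the \emph{quantum trace} $\tr$. The following inclusions are known.

\begin{introthm}[Ishibashi--Yuasa \cite{IY}, Huang--Wang \cite{HW}]\label{thm:known}
For a connected unpunctured marked surface with at least two marked points,
\[
\sS^q_{\fsl_3,\Sigma}[\partial^{-1}]\subset\sA^q_{\fsl_3,\Sigma}\subset\sU^q_{\fsl_3,\Sigma},
\qquad
\rS(\Sigma)/\ker\tr\ \subset\ \sA(\Sigma)\subset\sU(\Sigma).
\]
\end{introthm}

Equality is conjectured in \cite[Conjecture 3]{IY} for the first chain and in \cite{HW} for the second. The vanishing of $\ker\tr$ is conjectured in \cite{LY}, where it is proved for $n\le3$ and for polygons.

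\subsection{Comparison of the skein and cluster algebras}
We prove these statements for all unpunctured surfaces, with no condition on the number of marked points. The ground ring is $R=\bZ[\hq^{\pm1}]$, where $q=\hq^{2n^2}$.

\begin{introthm}[Sections \ref{sec:hw}--\ref{sec:one}]\label{thm:main}
For every $n\ge2$ and every connected triangulable unpunctured marked surface $\Sigma$, the quantum trace is injective and
\[
\rS(\Sigma)=\sA(\Sigma)=\sU(\Sigma).
\]
\end{introthm}

\begin{introthm}[Section \ref{sec:sl3}]\label{thm:sl3}
For every such $\Sigma$, the algebras of \cite{IY}, over their original ground ring, satisfy
\[
\sS^q_{\fsl_3,\Sigma}[\partial^{-1}]=\sA^q_{\fsl_3,\Sigma}=\sU^q_{\fsl_3,\Sigma}.
\]
The covering conjecture of \cite[\S6.4]{IY} also holds.
\end{introthm}

\begin{introcor}\label{cor:spec}
After specializing $\hq$ to any unit of any commutative domain, the quantum trace of $\rS(\Sigma)$ remains injective. The specialized skein algebra is therefore a domain, and it is generated by the cluster variables and the inverses of the frozen variables.
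\end{introcor}

The proof of Theorem \ref{thm:main} has four steps.
\begin{description}
\item[Step 1] We identify $\rS$ with a localization of the algebra $\sH$ of highest weight vectors in the \emph{non-reduced} stated skein algebra $\sS$. This gives the injectivity of $\tr$.
\item[Step 2] We prove $\rS=\sU$ by induction on the first Betti number. Cutting along an arc shows that an element of $\sU$ has denominators only on that arc. For two suitable arcs these denominators act on different tensor factors of $\sS\cong\mathcal O_q(SL_n)^{\otimes r}$, which forces them to cancel.
\item[Step 3] If there is only one marked point, we show by mutations that the off-diagonal entries of the matrix of a stated arc are cluster variables up to frozen factors.
\item[Step 4] We reach the diagonal entries by joining two arcs on a handle in two different ways.
\end{description}

\subsection{Related works}
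At $q=1$, Ishibashi--Oya--Shen \cite{IOS} proved $\sA=\sU$, and the equality with the $\fsl_3$-skein algebra, for surfaces with at least two marked points. The case of one marked point was settled for $n=2$ and $q=1$ by Canakci--Lee--Schiffler \cite{CLS}. To our knowledge it is new for $n\geq3$ even at $q=1$. For polygons, Cao--Huang--Wang \cite{CHW} identified the skein algebra with the quantum cluster algebra; see also Ishibashi--Oya \cite{IO} on quantum configuration spaces of flags. We claim no novelty for polygons, but we include a short proof of the statement that starts our induction.

Several ideas below have earlier sources. Step 1 extends the $SL_2$ comparison of \cite{LY2} and the $\fsl_3$ isomorphism quoted in \cite[\S3.1]{IY}. Step 2 is a substitute for the codimension two arguments of \cite{BFZ,IOS}, in the spirit of the covering conjecture. It uses a specialization argument similar to \cite{GLS}, and a lifting between seeds related to \cite{Qin} and to the splitting map of \cite{HW}. The use of matrix entries of arcs as generators comes from \cite{IOS,HW}, and sticking a strand to the boundary is the basic device of \cite{IY}. The mutations in Step 3 are modeled on double wiring diagrams \cite{BFZ} and on the braid group actions of \cite{GS}.

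We do not treat the conjecture on graphical bases \cite[Conjecture 4]{IY}. Nor do we claim that forming $\sU$ commutes with specializing $\hq$.

\subsection*{Organization of the paper}
Sections \ref{sec:skein} and \ref{sec:cluster} collect the facts on skein and cluster algebras that we use. Step 1 is carried out in Section \ref{sec:hw}, Step 2 in Section \ref{sec:comparison}, and Steps 3 and 4 in Section \ref{sec:one}. Section \ref{sec:sl3} translates the result into the setting of \cite{IY}.

\subsection*{Notation on marked surfaces and their triangulations}
Throughout, $\Sigma$ is a connected compact oriented surface with nonempty boundary, and $\bM\subset\partial\Sigma$ is a finite set meeting every boundary component. Disks with $|\bM|\le2$ are excluded, except as auxiliary surfaces. We thicken each marked point to a short boundary segment, called a \emph{gate}. The remaining pieces of $\partial\Sigma$ are the \emph{boundary intervals}. Arcs are simple and end on gates. Shrinking the boundary intervals to punctures gives the punctured bordered surfaces of \cite{LS,LY,HW}.

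Put $r=|\bM|-\chi(\Sigma)$. The three sides of a triangle of a triangulation $\Delta$ are distinct, since there are no interior punctures. Let $I(\Delta)$ be the set of points of the triangles with integral barycentric coordinates $(a,b,c)$, where $a+b+c=n$ and $a,b,c<n$. There are $3r-|\bM|$ edges and $2r-|\bM|$ triangles, so
\begin{equation}\label{eq:count}
|I(\Delta)|=r(n^2-1)-|\bM|\tbinom n2 .
\end{equation}

We write $[k]=\{1,\dots,k\}$, $[k,l]=\{k,\dots,l\}$, and $u[k]=\{u(1),\dots,u(k)\}$ for $u\in S_n$. The symbol $\le$ on $S_n$ is the right weak order. A \emph{unit} is an element of $R^\times$, and $\doteq$ means equality up to a unit.

For an $R$-module $L$ put $L^\cl=L\otimes_R\bC$, with $\hq\mapsto1$. A submodule is \emph{pure} if the quotient is torsion-free. Let $L$ be pure in a free module $F$. Localizing at the prime $(\hq-1)$ shows that $L^\cl$ embeds in $F^\cl$, that $L^\cl\ne0$ if $L\ne0$, and that $\dim L^\cl=\operatorname{rank}L$ when the rank is finite.

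\section{Skein algebras of unpunctured marked surfaces for $\fsl_n$}\label{sec:skein}

\subsection{Stated webs}
The stated skein algebra $\sS=\sS(\Sigma)$ is spanned by diagrams of oriented webs with $n$-valent sinks and sources and with ends on the gates. The ends on a gate have \emph{positions} along the gate and, independently, an order by \emph{height}. The product is given by stacking.

Let $V$ be the vector representation of $U_q(\fsl_n)$, with basis $v_1,\dots,v_n$ and dual weight basis $\phi_1,\dots,\phi_n$. An initial end of a strand carries a state $v_j$, and a terminal end carries a state $\phi_j$. The \emph{number} of $v_j$ is $j$, and that of $\phi_j$ is $n+1-j$. Thus number $1$ is the highest weight, and raising operators decrease numbers. We use the following facts. The first five are from \cite{LS}, and the last is from \cite{LY}.

\begin{itemize}
\item[(S1)] The gates give commuting actions of $U_q(\fsl_n)$, making $\sS$ a module algebra. The action at a gate is on the tensor product of the states there, taken in the order of heights. In particular $\sS$ is graded by one weight for each gate.

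\item[(S2)] \emph{Height exchange.} The gates can be directed, consistently along $\partial\Sigma$, so that the following holds. Suppose that two groups of ends occupy adjacent ranges of heights, and that the first group is at earlier positions than the second. Interchanging their heights amounts to applying to the states an $R$-matrix of the form
\[
q^{\pm(\mathrm{wt},\mathrm{wt})}\prod_{\alpha>0}\Bigl(1+\sum_{k\ge1}c_{\alpha,k}E_\alpha^k\otimes F_\alpha^k\Bigr).
\]
So the correction terms raise the earlier group and lower the later one.

\item[(S3)] \emph{Sticking.} A strand passing next to a gate equals $\sum_k\epsilon_kD_k$, where the $\epsilon_k$ are units and $D_k$ is obtained by cutting the strand into two ends with states $v_k,\phi_k$. The two new ends have consecutive heights, in whichever order we prescribe.

\item[(S4)] \emph{Vertices.} A crossing of two adjacent legs of a vertex can be removed at the cost of a unit. Hence a \emph{bundle}, meaning $k$ parallel legs of a sink which end at consecutive heights, depends on its states only through $\Lambda^k_qV$. Up to a unit, its state is thus a $k$-element set $I\subset[n]$, and repeated states give zero. A sink can be pushed onto a gate, where it becomes a unit times the $q$-antisymmetrization of the states $\phi_1,\dots,\phi_n$. If a bundle with state $I$ already ends there, this bundle disappears and the other legs receive the antisymmetrization of the $\phi_i$, $i\notin I$. The same holds for sources, with $v$ and $\phi$ interchanged.

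\item[(S5)] A \emph{saturated system} consists of $r$ disjoint arcs cutting $\Sigma$ into disks, each of which contains exactly one boundary interval. The skein algebra of a band around an arc is $O=\mathcal O_q(SL_n)$. For any height order of the ends of the bands, their inclusion induces a linear isomorphism $\Psi\colon O^{\otimes r}\to\sS$.

\item[(S6)] $\sS$ is a free $R$-module, and $\sS\otimes_R\Bbbk$ is a domain for every commutative $R$-algebra $\Bbbk$ which is a domain. This includes $O$.
\end{itemize}

By (S2), the strands of a crossingless diagram can be moved into separate layers. Hence (S5) shows that the stated arcs of a saturated system generate $\sS$.

For an arc $\gamma$ and sets with $|I|+|J|=n$, let $\gamma[I|J]$ be the \emph{bipod}: a sink on $\gamma$ with bundles of states $I$ and $J$ running to the two ends. If both ends are on one gate, $I$ is at the earlier end. A point $v=(a,b,c)\in I(\Delta)$ determines the sink in its triangle with bundles of states $[a],[b],[c]$ running to the three corners. Up to a unit this is the element $\mathfrak g_v$ of \cite{LY}, after applying the automorphism that reverses all orientations if necessary. We denote $\mathfrak g_v$ by $x_v$. The variables on an edge $\gamma$ are $\gamma[[k]\,|\,[n-k]]$, up to units.

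\begin{lem}\label{lem:order}
Let $u\le w$. Exchanging the heights of an earlier bundle with state $u[k]$ and a later bundle with state $w[l]$ multiplies the web by a unit.
\end{lem}
\begin{proof}
Let $\alpha$ be the root of a pair $i<j$. If $E_\alpha$ does not kill the state $u[k]$, then $j$ precedes $i$ in the one-line notation of $u$, and hence in that of $w$. Then $i\in w[l]$ implies $j\in w[l]$, so $F_\alpha$ kills the state $w[l]$. Apply (S2).
\end{proof}

\subsection{The reduced skein algebra}
An arc parallel to a boundary interval $\beta$ has a \emph{first end}, at the first position of a gate, and a \emph{last end}, at the last position of a gate. The two gates may coincide. Fix an orientation of the arc, and let $C_{st}$ be the \emph{corner arc} with state numbers $s$ at the first end and $t$ at the last. It is \emph{bad} if $s<t$. The \emph{reduced skein algebra} $\rS$ is the quotient of $\sS$ by the ideal generated by all bad arcs, of both orientations \cite{LY}.

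In $\beta[I|J]$ we put $I$ at the first end. The variables $x_v$ on boundary intervals are called \emph{frozen}.

\begin{lem}\label{lem:corner}
The following hold in $\rS$.
\begin{enumerate}
\item Let $D$ consist of parallel, equally oriented corner arcs with numbers $(s_i,t_i)$, whose heights are in the same order at both ends. Suppose $\sum s_i\le\sum t_i$. Then $D\doteq\prod C_{s_is_i}$ if $s_i=t_i$ for all $i$, and $D=0$ otherwise.
\item We have $\beta[[n-k]\,|\,J]=0$ for $J\ne[k]$. The frozen variables are invertible, and each $C_{ss}$ is a unit times a Laurent monomial in them.
\end{enumerate}
\end{lem}
\begin{proof}
Call $\sum s_i-\sum t_i$ the defect. Exchanging the heights of two first ends, or of two last ends, preserves it. Exchanging a first end with a last end gives a unit multiple of the same states, plus terms of smaller defect. So a diagram of negative defect, with any heights, is a combination of products of corner arcs of negative total defect. Each such product has a bad factor and vanishes.

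If $D$ has defect zero, we can separate its strands using only exchanges of a first end with a last end. Thus $D\doteq\prod C_{s_it_i}$, and (1) follows.

For (2), push the sink of $\beta[[n-k]\,|\,J]$ onto the first end. We obtain $k$ corner arcs whose first ends carry the antisymmetrization of the numbers $1,\dots,k$. By (1), the result is zero for $J\ne[k]$. For $J=[k]$ it is a unit times the product of $C_{11},\dots,C_{kk}$, in any prescribed order. For $k=n$ the bipod is a unit, so all $C_{ss}$ are invertible. Pushing the sink onto the last end treats the other orientation.
\end{proof}

\subsection{The three-term relation}
Let $P$ be a disk with $m$ gates, embedded in $\Sigma$ so that its gates are disjoint parts of gates of $\Sigma$. For an $n$-element set $Z\subset[m]\times[n]$, let $\langle Z\rangle\in\sS$ be the sink in $P$ which has a leg of state $v_i$ to the gate $t$ for each $(t,i)\in Z$.

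\begin{lem}\label{lem:plucker}
Let $|L|=n-2$, and let $a,b,c,d\notin L$ be distinct. Whenever two gates of $P$ lie in one gate of $\Sigma$, assume that any state set occurring below at the earlier one, and any occurring at the later one, have the form $u[k]$ and $w[l]$ with $u\le w$. Then there are units $\epsilon,\epsilon'$ with
\[
\langle Lab\rangle\langle Lcd\rangle=\epsilon\langle Lac\rangle\langle Lbd\rangle+\epsilon'\langle Lad\rangle\langle Lbc\rangle .
\]
\end{lem}
\begin{proof}
First work in $P$, with an extra gate $z$ added. The stated arcs from the $m$ gates to $z$ form an $n\times mn$ matrix. Entries from the same gate satisfy the quantum matrix relations. Entries from different gates commute according to (S2) at $z$. For a suitable one of the two directions of numbering the gates, these are again the quantum matrix relations, up to a factor $q^{\pm1/n}$. So we have a quantum $n\times mn$ matrix, twisted by a bicharacter in the gate degrees.

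Pushing the sink onto $z$ shows that $\langle Z\rangle$ is a unit times the maximal quantum minor with columns $Z$. The relation is now the short quantum Pl\"ucker relation \cite{LZ,Sc}, which has unit coefficients for either order of the factors in each product. Merging $z$ into a neighboring gate is a linear map which does not affect these webs. Hence the relation holds in $\sS(P)$.

Finally apply the linear map $\sS(P)\to\sS(\Sigma)$ given by a height order on the gates of $P$. The image of each product differs from the product of the images by height exchanges of bundles at different gates of $P$. These contribute units by Lemma \ref{lem:order}.
\end{proof}

\section{Quantum cluster algebras}\label{sec:cluster}

A quantum seed \cite{BZ} has a cluster $(x_i)_{i\in I}$ generating a quantum torus $T$. The columns $b_k\in\bZ^I$ of its exchange matrix, for mutable $k$, are linearly independent. The mutated variable $x_k'$ is a sum of two Laurent monomials with unit coefficients. Both have degree $-1$ in $x_k$, and their exponents differ by $b_k$. The two terms of $x_kx_k'$ are monomials without a common variable.

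The algebra $\sA$ is generated by all cluster variables and the inverses of the frozen ones, and $\sU$ is the intersection of the tori of all seeds. Let $T_k$ be the torus of the seed mutated at $k$. By \cite[\S5]{BZ}, we have $\sA\subset\sU=T\cap\bigcap_kT_k$, and $T\cap T_k$ is spanned by
\begin{equation}\label{eq:span}
x^\nu\quad(\nu_k\ge0)\qquad\text{and}\qquad x^\nu(x_k')^s\quad(\nu_k=0,\ s>0).
\end{equation}
The extreme coefficients of $(x_k')^s$ are units. It follows that $T\cap T_k$, and hence $\sU$, is pure in $T$.

\begin{thm}[L\^e--Yu \cite{LY}, Huang--Wang {\cite[Theorems 1.1--1.3]{HW}}]\label{thm:HW}
For each triangulation $\Delta$ there is an algebra homomorphism $\tr\colon\rS\to T$ to a quantum torus, sending the $x_v$, $v\in I(\Delta)$, to its generators. Its kernel does not depend on $\Delta$. Together with the Fock--Goncharov quiver, the $x_v$ form a quantum seed in the skew-field of fractions of $\rS/\ker\tr$. These seeds are mutation-equivalent for all $\Delta$. The resulting algebras satisfy $\tr(\rS)\subset\sU$, and $\tr(\rS)\subset\sA$ if $|\bM|\ge2$.
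\end{thm}

The next lemma allows us to recognize mutations without keeping track of quivers.

\begin{lem}\label{lem:recognize}
Let $X\in T\cap T_k$ be a sum of two Laurent monomials with unit coefficients, both of degree $-1$ in $x_k$. Suppose that the difference $d$ of their exponents is $\pm b_k$ or is a primitive vector. Then $X\doteq x_k'f$ for a Laurent monomial $f$ not involving $x_k$.

If moreover the two terms of $x_kX$ contain no negative power of a mutable variable and have no mutable variable in common, then $f$ involves only frozen variables.
\end{lem}
\begin{proof}
By \eqref{eq:span}, $X=x_k'f$ for a Laurent polynomial $f$ not involving $x_k$. Newton polytopes add under products, so $b_k=td$ with $0<|t|\le1$. The hypothesis gives $|t|=1$. Thus $f$ has only one term, and its coefficient is a unit. For the last assertion, compare the smallest exponent of each mutable variable on the two sides of $x_kX=x_kx_k'f$.
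\end{proof}

\section{Realization of the reduced skein algebra by highest weight webs}\label{sec:hw}

Let $\sH\subset\sS$ consist of the elements killed by all raising operators at all gates. It is a graded pure subalgebra containing the $x_v$. For $0\ne h\in\sH$ homogeneous, the Leibniz rule and (S6) give
\begin{equation}\label{eq:cancel}
s\in\sS,\quad sh\in\sH\quad\Longrightarrow\quad s\in\sH .
\end{equation}
A frozen variable has no crossings with other webs. By (S2), it therefore commutes with each homogeneous element of $\sH$ up to a unit.

Put $G=SL_n(\bC)$, and let $N\subset G$ be the maximal unipotent subgroup of the raising operators. At $\hq=1$ heights are irrelevant, so $\Psi$ becomes an algebra isomorphism $\bC[G^r]\cong\sS^\cl$. The group $G^{\bM}$ acts on each factor of $G^r$ by left and right translation, through the gates at the two ends of the corresponding arc. We have $\sH^\cl\subset\bC[G^r]^{N^{\bM}}$.

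\begin{thm}\label{thm:hw}
\begin{enumerate}
\item Every element of $\rS$ has the form $hf^{-1}$, where $h$ is the image of an element of $\sH$ and $f$ is a monomial in the frozen variables.
\item The map $\sH\to T$ is injective.
\item The map $\tr\otimes\Bbbk$ is injective for every commutative $R$-algebra $\Bbbk$ which is a domain.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The elements $hf^{-1}$ form a subalgebra, so it is enough to treat a stated arc $g$. Consider one end of $g$, and the boundary interval $\beta$ which follows its gate. The bipods $\beta[[n-k]\,|\,J]$ have a highest weight state at the first end and a variable state $J$ in $\Lambda^k_qV$ at the last end. The modules $\Lambda_q^{j-1}V\otimes V$ and $\Lambda_q^jV\otimes V^*$ contain highest weight vectors
\begin{equation}\label{eq:fork}
\sum_{i\le j}\epsilon_i\,v_{[j]\setminus i}\otimes v_i,
\qquad
\sum_{i\ge j}\epsilon_i'\,v_{[j-1]\cup i}\otimes\phi_i
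\end{equation}
with unit coefficients. The same is true with the tensor factors reversed. In each sum only the term $i=j$ has a highest weight first factor.

Multiply $g$ on the left by such a bipod for its upper end, and on the right by one for its lower end. If the ends lie on different gates, either may be called upper. Each last end is now adjacent in height to the corresponding end of $g$. If this end of $g$ had the state $v_j$ or $\phi_j$, give the pair the corresponding vector \eqref{eq:fork} as its state. At every gate the total state is a tensor product of highest weight vectors, so we obtain an element $h\in\sH$.

By Lemma \ref{lem:corner}, only one term of $h$ survives in $\rS$. Thus $h\doteq f_1gf_2$ in $\rS$, where each $f_i$ is a frozen variable or $1$. This proves (1).

(2) For generic $g\in G$ we have $N\cap gNg^{-1}=1$. Every gate meets an arc of the saturated system, so $N^{\bM}$ acts on $G^r$ with trivial generic stabilizer. By \eqref{eq:count}, the domain $\sH^\cl$ has transcendence degree at most $|I(\Delta)|$. Its image in $T^\cl$ contains $|I(\Delta)|$ algebraically independent elements. A nonzero prime ideal would lower the transcendence degree, so $\sH^\cl\to T^\cl$ is injective. The kernel of $\sH\to T$ is pure in $\sS$ and has zero specialization. Hence it is zero.

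(3) By (1), it suffices to consider the image in $\rS\otimes\Bbbk$ of an element $h\in\sH\otimes\Bbbk$ with zero trace. By (2), there is a monomial $m$ in the $x_v$ such that $hm$ is a polynomial in the $x_v$ within $\sH\otimes\Bbbk$. Taking the trace shows that this polynomial is zero. The image of $m$ in the domain $\sS\otimes\Bbbk$ is nonzero, since its trace is nonzero. So the image of $h$ in $\sS\otimes\Bbbk$ vanishes.
\end{proof}

From now on we regard $\sH\subset\rS=\sH[\partial^{-1}]\subset\sU\subset T$. The grading of $\sH$ extends to $T$.

\section{Comparison of quantum cluster algebras and skein algebras}\label{sec:comparison}

In this section we prove $\sU=\rS$. Integrality will come from the following observation.

\begin{lem}\label{lem:flat}
Let $\rho$ be an endomorphism of a free $R$-module $F$ which is injective on $F/\mathfrak pF$ for every prime $\mathfrak p$. Then $\rho\otimes1$ is injective on $F\otimes Z$ for every $R$-module $Z$, and $\operatorname{coker}\rho$ is torsion-free.
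\end{lem}
\begin{proof}
We may assume that $Z$ is finitely generated. It then has a finite filtration with quotients $R/\mathfrak p$, which gives the first claim. Taking $Z=R/cR$ gives the second.
\end{proof}

By (S6), the lemma applies to multiplication on $\sS$ by any monomial in the $x_v$.

\subsection{Polygons}

\begin{prop}\label{prop:polygon}
If $\Sigma$ is a disk, then $\sU=\rS$.
\end{prop}
\begin{proof}
A saturated system is a tree, so $G^r=G\backslash G^{\bM}$. By the Peter--Weyl decomposition of $O$, each weight space of $\sH$ has finite rank, equal to the dimension of the corresponding classical space of tensor invariants. Hence $\sH^\cl=\bC[(G/N)^{\bM}]^G$.

The weight of $x_v$ consists of two or three fundamental weights, at distinct gates, and its weight space is one-dimensional. So $x_v$ specializes to a nonzero multiple of the Fock--Goncharov coordinate of $v$. It is irreducible in the factorial ring $\bC[G^r]$. Indeed, its factors are again highest weight vectors, and there is no nonconstant one whose weight is supported at a single gate or is zero.

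By \cite[Theorem 4.3]{IOS}, the ring $\sH^\cl[\partial^{-1}]$ is the classical upper cluster algebra of the Fock--Goncharov seed. By \cite{BFZ}, this is the intersection of the Laurent rings of that seed and its neighbors. The neighboring variables lie in $\sH^\cl[\partial^{-1}]\subset T^\cl\cap T_k^\cl$. Their exchange binomials are therefore divisible by ours, hence proportional to ours. Consequently
\begin{equation}\label{eq:classical}
\sH^\cl[\partial^{-1}]=T^\cl\cap\bigcap_kT_k^\cl .
\end{equation}

Let $z\in\sU$. After multiplying $z$ by a frozen monomial, we can choose a monomial $m$ in the mutable $x_v$ with $zm\in\sH_\Lambda$. Here $\sH_\Lambda$ is the sum of the weight spaces for a finite set $\Lambda$ of weights. Put
\[
W=\{a\in\sH_\Lambda\mid am^{-1}\in\sU\}.
\]
This is a pure submodule of $\sS$, and it contains $\sH_{\Lambda-\deg m}\,m$.

For $a\in W$, the specialization of $am^{-1}$ lies in \eqref{eq:classical}. Since $m$ is coprime to the frozen variables in $\bC[G^r]$, this specialization lies in $\sH^\cl$. Thus $W^\cl\subset\sH^\cl_{\Lambda-\deg m}\,m$, and $W$ has the same rank as $\sH_{\Lambda-\deg m}\,m$. It follows that $czm\in\sH m$ for some $0\ne c\in R$. Lemma \ref{lem:flat} gives $zm\in\sS m$, and \eqref{eq:cancel} gives $z\in\sH$.
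\end{proof}

\subsection{Cutting along an arc}

\begin{prop}\label{prop:cut}
Let $c$ be a nonseparating arc, and let $\widetilde\Sigma$ be the surface cut along $c$. Assume $\sU(\widetilde\Sigma)=\rS(\widetilde\Sigma)$. Then for every $z\in\sU(\Sigma)$ there is a monomial $m$ in the variables on $c$ such that $zm$ and $mz$ lie in $\rS(\Sigma)$.
\end{prop}
\begin{proof}
Choose a triangulation containing $c$. A tilde will denote the corresponding objects for $\widetilde\Sigma$. The gates of $\widetilde\Sigma$ are parts of gates of $\Sigma$, and a height order on them gives a linear map $\iota\colon\widetilde\sS\to\sS$. By (S1) it sends $\widetilde\sH$ into $\sH$. By (S2), for homogeneous $a,b\in\widetilde\sH$,
\[
\iota(ab)=q^{\kappa(\deg a,\deg b)}\iota(a)\iota(b)
\]
with $\kappa$ bilinear. Indeed, the two sides differ by height exchanges in which the earlier group has highest weight.

Thus $\iota$ is an algebra homomorphism on $\widetilde\sH$ for a twisted product. It sends each $\tilde x_v$ to a unit times the corresponding $x_v$, so it extends to $\iota\colon\widetilde T\to T$ with the same twisted multiplicativity. On exponents it induces the surjection $\pi$ which identifies the points on the two copies of $c$. The kernel of $\pi$ is supported on frozen indices. For each mutable index $k$ of $\widetilde\Sigma$ we have $\pi(\tilde b_k)=b_k$.

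Fix such a $k$. By hypothesis, $\tilde x_k'$ lies in $\widetilde\sH$ after multiplication by a frozen monomial of $\widetilde\Sigma$. The image of that monomial is invertible in $T_k$, so $\iota(\tilde x_k')\in T_k$. Lemma \ref{lem:recognize} gives
\begin{equation}\label{eq:iota}
\iota(\tilde x_k')\doteq x_k'f,
\end{equation}
where $f$ is a Laurent monomial not involving $x_k$.

The $b_k$ are linearly independent. We can therefore choose a set-theoretic section $\sigma$ of $\pi$ with $\sigma(\nu+b_k)=\sigma(\nu)+\tilde b_k$ for all $\nu$ and all mutable $k$ of $\widetilde\Sigma$. Each $y\in T$ has a unique preimage $\tilde y\in\widetilde T$ supported on the image of $\sigma$, and $y\mapsto\tilde y$ is linear.

This lifting sends $T\cap T_k$ into $\widetilde T\cap\widetilde T_k$. We check this on the elements \eqref{eq:span}; it is clear for those of the first kind. By \eqref{eq:iota}, an element of the second kind is, up to a unit, the image of some $\tilde x^{\mu}(\tilde x_k')^s$ with $\mu_k=0$. The support of the latter lies in one coset of $\bZ\tilde b_k$. Changing $\mu$ by an element of $\ker\pi$ moves this support into the image of $\sigma$, as required.

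It follows that $\tilde z\in\sU(\widetilde\Sigma)=\widetilde\sH[\partial^{-1}]$. Clear its frozen denominators on either side, and apply $\iota$ to each homogeneous component. The frozen variables of $\widetilde\Sigma$ map to frozen variables of $\Sigma$ and to variables on $c$. This proves the assertion.
\end{proof}

\subsection{Inclusion $\sU\subset\rS$}

\begin{prop}\label{prop:two}
Let $c_1,c_2$ be distinct arcs of a saturated system, and let $m_i$ be a monomial in the variables on $c_i$. If $z\in\sU$ satisfies $zm_1\in\rS$ and $m_2z\in\rS$, then $z\in\rS$.
\end{prop}
\begin{proof}
After multiplying $z$ on the right by a frozen monomial, we may assume that $a=zm_1$ and $b=m_2z$ lie in $\sH$. Then $m_2a=bm_1$ holds in $\sS$.

Choose the height order in (S5) so that on each gate the ends of $c_2$ are the highest and those of $c_1$ are the lowest. If both ends of $c_1$ lie on one gate, put the earlier end higher. If both ends of $c_2$ lie on one gate, put the earlier end lower. Write $\sS\cong O\otimes F\otimes O$, where the first factor belongs to $c_2$, the last belongs to $c_1$, and $F$ is free.

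Let $e$ be a variable on $c_1$. Right multiplication by $e$ places its bundles below all other ends. If the ends of $c_1$ are on different gates, this is simply right multiplication in the last factor $O$. Otherwise one exchange is needed, between the earlier bundle of $e$ and the ends at the later end of the band of $c_1$. The earlier bundle has highest weight, so the exchange contributes only a power of $q$, depending on the weight in the last factor. The same argument applies to left multiplication by a variable on $c_2$.

Thus right multiplication by $m_1$ is $1\otimes1\otimes\rho_1$, and left multiplication by $m_2$ is $\rho_2\otimes1\otimes1$. Each $\rho_i$ is a composite of invertible diagonal operators and multiplications by quantum minors. By (S6), it satisfies the hypothesis of Lemma \ref{lem:flat}.

The class of $a$ in $O\otimes F\otimes\operatorname{coker}\rho_1$ is killed by $\rho_2\otimes1\otimes1$, so it is zero. Hence $a=sm_1$ with $s\in\sS$. By \eqref{eq:cancel} we have $s\in\sH$, and so $z=s$.
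\end{proof}

\begin{thm}\label{thm:SU}
For every $\Sigma$ we have $\rS=\sU$.
\end{thm}
\begin{proof}
We use induction on the first Betti number, starting with Proposition \ref{prop:polygon}. If $\Sigma$ is not a disk, there are disjoint nonseparating arcs $c_1,c_2$ such that every component of $\Sigma\setminus(c_1\cup c_2)$ contains a boundary interval. For an annulus, take an arc joining the two boundary components, and the arc obtained by moving one of its ends across a boundary interval. In all other cases we can choose $c_1\cup c_2$ with connected complement.

Cutting the complementary pieces further extends $c_1,c_2$ to a saturated system. The induction hypothesis holds for the surface cut along either $c_i$. Propositions \ref{prop:cut} and \ref{prop:two} now give $\sU\subset\rS$. The other inclusion is part of Theorem \ref{thm:HW}.
\end{proof}

Together with Theorem \ref{thm:HW}, this proves Theorem \ref{thm:main} when $|\bM|\ge2$.

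\section{Inclusion $\rS\subset\sA$ for one marked point}\label{sec:one}

Assume now that $|\bM|=1$. Then $\Sigma$ has positive genus, one gate, and one boundary interval $\beta$.

\subsection{Bipods as cluster variables}
Write $y\sim y'$ if the two elements agree up to a unit and a Laurent monomial in the frozen variables. We say that a labeled family in $\rS$ \emph{is a cluster} if its members correspond bijectively, up to $\sim$, to the mutable variables of a seed. Since $\rS\subset\sU$, Lemma \ref{lem:recognize} gives the following rule.

\begin{itemize}
\item[$(*)$] Suppose that a family is a cluster, and that $X\in\rS$ satisfies $yX=\epsilon y_1y_2+\epsilon'y_3y_4$ with units $\epsilon,\epsilon'$. Suppose that $y,y_1,\dots,y_4$ agree up to $\sim$ with members having distinct labels, except that $y_3$ and $y_4$ may be units. Then replacing $y$ by $X$ gives a cluster.
\end{itemize}

\begin{prop}\label{prop:bipod}
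Let $\gamma$ be a nonseparating arc, let $u\le w$, and let $0<k<n$. Then $\gamma[u[k]\,|\,w[n-k]]$ agrees with a cluster variable up to $\sim$.
\end{prop}
\begin{proof}
Choose $\Delta$ with a triangle $\tau$ whose sides are $\beta,\gamma,\gamma'$, so that the ends of edges occur along the gate in the order
\[
\beta,\ \gamma',\ \dots,\ \gamma',\ \gamma,\ \dots,\ \gamma,\ \beta .
\]
Call the positions from the first end of $\gamma$ to the second, inclusive, \emph{inner}. Every corner of a triangle other than $\tau$ is either inner or earlier than all inner positions.

Fix a reduced word for the longest element $w_0$, with prefixes $1=u_0<\dots<u_\ell=w_0$. A \emph{path} $\Gamma$ goes from $(0,\ell)$ to a diagonal point $(c,c)$ by $\ell$ steps, each of the form $(a,b)\to(a+1,b)$ or $(a,b)\to(a,b-1)$. Let $\cX(\Gamma)$ consist of:
\begin{itemize}
\item the bipods $\gamma[u_a[k]\,|\,u_b[n-k]]$ for $(a,b)\in\Gamma$ and $0<k<n$, labeled by their pairs of state sets;
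\item for each $v\in I(\Delta)$ outside the closed triangle $\tau$, the web $x_v$ with the state $[k]$ of each inner bundle replaced by $u_c[k]$.
\end{itemize}
Each step of $\Gamma$ contributes exactly one new bipod. By Lemma \ref{lem:order}, all these webs are defined up to units. We prove that $\cX(\Gamma)$ is a cluster for every word and every path. This suffices, since we may take a word passing through $u$ and $w$, and a path through the corresponding point.

\smallskip
\emph{The initial cluster.} Let $\Gamma_0$ be the path ending at $(0,0)$, and take the word $(s_{n-1}\cdots s_1)(s_{n-1}\cdots s_2)\cdots(s_{n-1})$. The sets $u_b[k]$ for this word are the proper nonempty sets of the form $[i]\cup[n-j+1,n]$.

A variable $x_v$ of $\tau$ which is not on $\beta$ has $i$ legs to the later end of $\gamma$ and $n-i-j>0$ legs to the earlier end. Its remaining $j$ legs follow the former bundle and then run along $\beta$. Stick these $j$ legs to the gate by (S3) before they run along $\beta$, placing the resulting corner arcs below everything else. Each term is the product of a bipod on $\gamma$ and $j$ corner arcs whose first numbers are $1,\dots,j$. The bipod vanishes unless the new states are distinct, and then Lemma \ref{lem:corner} leaves exactly one term. Therefore
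\[
x_v\sim\gamma\bigl[[n-i-j]\,\big|\,[i]\cup[n-j+1,n]\bigr].
\]
So $\cX(\Gamma_0)$ is the cluster of $\Delta$. In particular, for any word and any path, the bipods at $(0,\ell)$ agree up to $\sim$ with the variables on $\gamma'$.

\smallskip
\emph{Changing the word.} A commutation move does not change $\cX(\Gamma_0)$. A braid move interchanges two sets $Sb$ and $Sac$, where $a<b<c$, and both words contain the sets $Sa,Sc,Sab,Sbc$. Put $D_J=\gamma[[n-|J|]\,|\,J]$. Lemma \ref{lem:plucker} expresses the product of $D_{Sb}$ and $D_{Sac}$, in either order, as
\[
\epsilon D_{Sa}D_{Sbc}+\epsilon'D_{Sc}D_{Sab}.
\]
By $(*)$, the family $\cX(\Gamma_0)$ is a cluster for every reduced word.

\smallskip
\emph{Interchanging two steps.} Suppose that two paths differ only in how they go from $(a,b)$ to $(a+1,b-1)$. Write $u_{a+1}=u_as_i$ and $u_b=u_{b-1}s_j$. If $i+j\ne n$, their families coincide. If $i+j=n$, put
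\[
I=u_a[i],\qquad I'=u_{a+1}[i],\qquad J=u_b[j],\qquad J'=u_{b-1}[j].
\]
The families then differ by exchanging $\gamma[I'|J]$ and $\gamma[I|J']$. Since $a+1\le b-1$, Lemma \ref{lem:plucker} applies and expresses their product as
\[
\epsilon\,\gamma[I|J]\,\gamma[I'|J']+\epsilon'\,\gamma[I\cup I'\,|\,J\cap J']\,\gamma[I\cap I'\,|\,J\cup J'].
\]
These four factors are common members of the two families, except that the last two may be units. By $(*)$, if one family is a cluster then so is the other.

\smallskip
\emph{Changing the last step.} Let $\Gamma$ end with $(c,c+1)\to(c,c)$, and let $\Gamma'$ end with $(c,c+1)\to(c+1,c+1)$ instead. Write $u=u_c$ and $u'=u_{c+1}=us_i$. Only bundles with exactly $i$ legs distinguish $u$ from $u'$.

A \emph{slot} is an inner bundle with $i$ legs of a web $x_v$, where $v$ lies in a closed triangle other than $\tau$. At an inner corner the slots belong to the points $(i,n-i-d,d)$ for $0\le d\le n-i$. Here the first coordinate refers to that corner, and $d$ increases from its later side to its earlier side. Adjacent corners share the slot on their common edge. Hence all the slots form a chain $\sigma_0,\dots,\sigma_p$, running from the later end of $\gamma$ to the earlier end.

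Let $\cX_t$ be the family in which the slots $\sigma_0,\dots,\sigma_{t-1}$ have state $u'[i]$ and the slots $\sigma_{t+1},\dots,\sigma_p$ have state $u[i]$. The web carrying $\sigma_t$ is included twice: as $z_t$, with state $u[i]$ in that slot, and as $z_t'$, with state $u'[i]$. All other states, and the other bipods from earlier points of the path, are as in $\cX(\Gamma)$. Then $\cX_0=\cX(\Gamma)$ and $\cX_p=\cX(\Gamma')$. This includes the case $2i=n$, where $\sigma_0$ and $\sigma_p$ belong to the same web. The family $\cX_{t+1}$ is obtained from $\cX_t$ by replacing $z_t$ with $z_{t+1}'$.

The slots $\sigma_t,\sigma_{t+1}$ lie at one corner of a triangle, at points $(i,a,d)$ and $(i,a-1,d+1)$. The other two corners of this triangle are not adjacent to it along the gate, because no triangle has two sides identified. They therefore share no slot with it, and each takes all its states from a single permutation. This permutation is $1$ for a corner which is not inner, $u$ for an earlier inner corner, and $u'$ for a later one. So the hypothesis of Lemma \ref{lem:plucker} holds.

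Call these two permutations $w_1,w_2$. Take for $L$ the state sets $u[i-1]$, $w_1[a-1]$, $w_2[d]$ at the three corners. Take as the four further indices $u(i)$ and $u(i+1)$ at the first corner, $w_1(a)$ at the second, and $w_2(d+1)$ at the third. The product of $z_t$ and $z'_{t+1}$, in either order, is then
\[
\epsilon\,z_t'z_{t+1}+\epsilon'\,y\,y',
\]
where $y,y'$ are the current webs at the points $(i+1,a-1,d)$ and $(i-1,a,d+1)$. If $i+1=n$, then $y$ is a unit. Distinct points of the triangle have distinct labels, so $(*)$ applies in both directions. Hence $\cX(\Gamma)$ is a cluster if and only if $\cX(\Gamma')$ is.

\smallskip
A path is a word of length $\ell$ in two kinds of steps. Interchanging adjacent steps and changing the last step connect all such words. This completes the proof.
\end{proof}

\subsection{The diagonal entries}
For an oriented arc $g$, let $g_{ij}$ be the stated arc with $v_j$ at the initial end and $\phi_i$ at the terminal end, the initial end being higher. Call $g$ \emph{forward} if its initial end is earlier than its terminal end, and \emph{backward} otherwise.

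\begin{prop}\label{prop:entries}
For every oriented nonseparating arc $g$, all the entries $g_{ij}$ belong to $\sA$.
\end{prop}
\begin{proof}
Let $\gamma$ be the underlying arc. By (S4), $g_{ij}$ is a unit times a bipod on $\gamma$ with states $\{j\}$ and $[n]\setminus i$. If $i\ne j$, choose $u$ with $u(1)=j$ and $u(n)=i$. Proposition \ref{prop:bipod} with $w=u$ gives $g_{ij}\in\sA$, whether $g$ is forward or backward.

For the diagonal entries we use induction on $j$. Assume that $g_{ll}\in\sA$ for all $l<j$ and all oriented nonseparating $g$.

\smallskip
\emph{Forward arcs.} Let $g$ be forward, and let $\bar g$ be its reverse. For $1\le m\le j$, let $\cV_m$ be the span of the following webs with one sink on $\gamma$. There are $m$ legs to the earlier end, with arbitrary states and heights. The other legs form a bundle to the later end, whose state $J$ contains $[j+1,n]$.

The span of these states $J$ is stable under lowering operators. By (S2), $\cV_m$ is therefore spanned by the bipods $\gamma[I|J]$ with $J\supset[j+1,n]$ and with the later bundle higher. We show $\cV_m\subset\sA$ by descending induction on $m$.

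If $J=[m+1,n]=w_0[n-m]$, the bipod is in $\sA$ by Proposition \ref{prop:bipod}, or is a unit when $m=n$. This covers the case $m=j$.

Any other $J$ contains some $l<j$. By (S4), we may make the leg with state $v_l$ an outermost leg of the later bundle, and also its highest leg. Drag this leg along $\gamma$ to the earlier end, and stick it to the gate there. Place the two new ends immediately below $v_l$, with $\phi_k$ above $v_k$. This gives
\[
\gamma[I|J]=\sum_k\epsilon_k\,\bar g_{kl}\,W_k,\qquad W_k\in\cV_{m+1}.
\]
All $\bar g_{kl}$ belong to $\sA$, since $l<j$. This completes the descending induction. In particular $g_{jj}\in\cV_1\subset\sA$.

\smallskip
\emph{Backward arcs.} Take two disjoint arcs on a handle, with ends at four positions $1<2<3<4$ of the gate: an arc $d$ from $1$ to $3$, and an arc $y$ from $4$ to $2$. Joining the ends $3,4$ gives a forward arc $a$ from $1$ to $2$. Joining the ends $1,2$ gives a backward arc $b$ from $4$ to $3$. All four arcs are nonzero in $H_1(\Sigma,\partial\Sigma)$, hence nonseparating. By the classification of surfaces, every nonseparating backward arc is the arc $b$ of such a configuration.

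Let $D^{h}(i,k)$ be the diagram $d\cup y$ with states $v_i,\phi_i,\phi_k,v_k$ at the positions $1,2,3,4$. The superscript $h$ lists the ends from highest to lowest. Then
\[
D^{1342}(j,k)=d_{kj}\,y_{jk},\qquad D^{4213}(k,j)=y_{kj}\,d_{jk}.
\]
Both belong to $\sA$ for $k\ne j$. By (S3),
\[
a_{jj}=\sum_k\epsilon_kD^{1342}(j,k),\qquad b_{jj}=\sum_k\epsilon_k'D^{4213}(k,j).
\]
We already know that $a_{jj}\in\sA$. The first equation thus gives $D^{1342}(j,j)\in\sA$. Now change the heights in the order
\[
1342\ \to\ 1432\ \to\ 4132\ \to\ 4123\ \to\ 4213 .
\]
By (S2), $D^{1432}(j,j)$ is a unit times $D^{1342}(j,j)$ plus a combination of the $D^{1342}(j,k)$ with $k\ne j$. So it belongs to $\sA$. The next two exchanges involve equal states and contribute only units. Hence $D^{4123}(j,j)\in\sA$.

Finally, $D^{4123}(j,j)$ is a unit times $D^{4213}(j,j)$ plus a combination of the $D^{4213}(k,j)$ with $k\ne j$. Therefore $D^{4213}(j,j)\in\sA$, and the second equation gives $b_{jj}\in\sA$. This completes the induction on $j$.
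\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:spec}]
For $|\bM|=1$, a saturated system has connected complement, so its arcs are nonseparating. Their entries generate $\rS$, and Proposition \ref{prop:entries} gives $\rS\subset\sA$. For $|\bM|\ge2$ this inclusion is in Theorem \ref{thm:HW}. In both cases Theorems \ref{thm:hw} and \ref{thm:SU} give $\rS\subset\sA\subset\sU=\rS$. The corollary follows from this equality and Theorem \ref{thm:hw}(3).
\end{proof}

\section{The $\fsl_3$-skein algebra}\label{sec:sl3}

\begin{proof}[Proof of Theorem \ref{thm:sl3}]
Let $n=3$, and identify the parameter $A$ of \cite{IY} with $q^{1/3}$, so that $A^{1/2}=\hq^3$. The ring $R$ is free of finite rank over $\bZ[A^{\pm1/2}]$. We may therefore extend all algebras of \cite{IY} to $R$ before proving the equalities. Write $\sS_3$, $\sA_3$, $\sU_3$ for the extended skein, cluster and upper cluster algebras.

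Send a tangled trivalent graph to the stated web with the same diagram, with its elevations as heights, and with state number $1$ at every end. We check that this defines a homomorphism $\Phi\colon\sS_3\to\sH$. For $n=3$ the interior relations of $\sS$ are Kuperberg's relations with parameter $A$ \cite{LS}. The boundary relations of \cite[Definition 2.2]{IY} are of three kinds.
\begin{itemize}
\item A cap, or a trivalent vertex, attached to two ends of consecutive heights gives zero. This holds because the two highest weights add up to a weight which does not occur in the trivial module or in $V,V^*$.
\item Exchanging the heights of two ends gives $A^{\pm2}$ for equal orientations and $A^{\pm1}$ for opposite ones. This is (S2), which has the same sign of the exponent in both cases. The sign agrees with \cite{IY}: in both algebras it is determined by resolving the crossing in the boundary Reidemeister move (bR) for two equally oriented strands.
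\item An $H$-web attached to two ends can be removed. This follows from the preceding relations by resolving the crossing in (bR) for two oppositely oriented strands.
\end{itemize}

Take a triangulation with all signs positive. By (S4), $\Phi$ sends its web cluster to the $x_v$, up to units. By \cite[Corollary 3.3]{IY}, $\sS_3$ lies in the quantum torus of this cluster. Hence $\Phi$ is injective and extends to an isomorphism of quantum tori.

Both seeds have the Fock--Goncharov quiver, up to reversing all arrows. The variables of the neighboring seeds belong to $\sS_3$ by \cite[\S5]{IY}, so their images lie in $\sU$. Lemma \ref{lem:recognize} identifies these images with the $x_k'$, up to units. Thus $\Phi(\sU_3)=\sU$. Applying the same lemma along any sequence of mutations shows that all cluster variables correspond up to units. Hence $\Phi(\sA_3)=\sA$.

It remains to see that $\Phi(\sS_3[\partial^{-1}])=\rS$. Consider the elements $h$ constructed in the proof of Theorem \ref{thm:hw}(1). For $n=3$, each boundary bipod used there is a unit, or a unit times a single corner arc. Each vector \eqref{eq:fork} is, up to a unit, one of the following:
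\begin{itemize}
\item a single state of number $1$;
\item the state produced by a trivalent vertex whose third leg has number $1$, as in (S4);
\item the invariant state produced by joining the two ends, as in (S3).
\end{itemize}
So every such $h$ is a unit times the image of a tangled trivalent graph. These elements and the frozen variables with their inverses generate $\rS$. Theorem \ref{thm:main} now gives $\sS_3[\partial^{-1}]=\sA_3=\sU_3$.

Finally, the lemmas of \cite[\S6.4]{IY} identify the intersection $\bigcap_E\sS^q_{\fsl_3,\Sigma}[(\Delta;E)^{-1}]$, over the interior edges $E$ of $\Delta$, with $\sU^q_{\fsl_3,\Sigma}$. We have just shown that this algebra is $\sS^q_{\fsl_3,\Sigma}[\partial^{-1}]$, which is the covering conjecture.
\end{proof}

\end{document}
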